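\documentclass[12pt]{amsart}
\usepackage[a4paper, margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{que}[thm]{Question}
\newtheorem{cond}[thm]{Condition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fpb}{\overline{\F}_p}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\title[Rationality in families over $\Fpb$]{Rationality is not a deformation invariant over the algebraic closure of a finite field}
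\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every odd prime $p$, we construct a smooth projective family of unirational fivefolds over a curve over $\Fpb$ in which infinitely many closed fibers are rational and infinitely many are not stably rational. Over $\C$, families with both kinds of fibers were found by Hassett, Pirutka and Tschinkel. They detect irrationality by specialization, which is not available over $\Fpb$. Our family is defined over $\Z[1/2]$, and we decide the rationality of every geometric fiber in terms of the endomorphism ring of an elliptic curve. The obstruction is an unramified class of degree three on the product of a conic and a quadric surface. It is nonzero precisely when a certain Brauer class on a Kummer surface is nonzero. We also obtain a variety over $\Q$ which is rational modulo a positive proportion of primes and geometrically stably irrational modulo a positive proportion of primes.
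\end{abstract}

\maketitle

\section{Introduction}\label{intro}

In this paper, we show that a rational variety and a stably irrational variety, both defined over the algebraic closure of a finite field, can lie in the same smooth projective family. Over $\C$, the first such families are due to Hassett, Pirutka and Tschinkel \cite{HPT}, and many more were given by Schreieder \cite[Theorem 2]{Sch1}. Our contribution is a family in which the obstruction to rationality can be computed on the smooth fibers themselves.

An $n$-dimensional variety $Y$ over a field $k$ is \emph{rational} if it is birational to $\PP^n_k$. It is \emph{stably rational} if $Y\times\PP^m_k$ is rational for some $m\geq0$. We study the following question.

\begin{que}\label{question}
Let $\mathscr{Y}\to B$ be a smooth projective morphism with geometrically connected fibers, where $B$ is a variety over $\Fpb$. If the fiber over one point of $B(\Fpb)$ is rational, is the fiber over every point of $B(\Fpb)$ rational, or at least stably rational?
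\end{que}

The irrational fibers in \cite{HPT} and \cite{Sch1} are obtained by the specialization method of Voisin \cite{Voisin} and Colliot-Th\'el\`ene and Pirutka \cite{CTP}. This method needs a nontrivial valuation on the field of definition. In characteristic $p$, it therefore applies only over fields which are transcendental over $\F_p$; compare \cite[Theorem 1.3]{Sch2}. It proves irrationality outside a countable union of proper closed subsets of the base, and such a union may contain all $\Fpb$-points. As far as we know, Question \ref{question} has remained open.

To state our answer, we put
$$U:=\Spec\Z\Big[s,\frac{1}{2s(s^2-1)}\Big],\qquad \mu:=\Big(\frac{1-s}{1+s}\Big)^2 .$$
For a field $k$ of characteristic different from $2$ and $s\in U(k)=k\setminus\{0,\pm1\}$, we have the elliptic curve
$$E_s\colon\ w^2=y(y-1)(y-\mu)$$
with origin $O$ at infinity. It has the points $T_0:=(0,0)$ and $T_1:=(1,0)$ of order $2$. When $k$ is algebraically closed, we consider the following condition on $s$.

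\begin{cond}\label{cond}
Every endomorphism of $E_s$ maps the subgroup $\{O,T_0\}$ into itself.
\end{cond}

We prove the following theorem.

\begin{thm}\label{main}
There exists a smooth projective morphism $\mathscr{Y}\to U$, whose geometric fibers are unirational varieties of dimension $5$, with the following properties. Let $k$ be an algebraically closed field of characteristic different from $2$, and let $Y_s$ denote the fiber over $s\in U(k)$.
\begin{enumerate}
\item If $s$ does not satisfy Condition \ref{cond}, then $Y_s$ is rational.
\item If $s$ satisfies Condition \ref{cond}, then $H^3_{\nr}(k(Y_s)/k,\Z/2)\neq0$. In particular, $Y_s$ is not stably rational.
\item If $k=\Fpb$, each of these two cases occurs for infinitely many $s\in U(k)$.
\end{enumerate}
\end{thm}

Taking products with projective spaces, we see that Question \ref{question} has a negative answer for every odd $p$ and in every relative dimension at least $5$.

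\begin{rem}
The variety $Y_s$ is birational to the hypersurface
$$z_0^2-xz_1^2-(y-1)z_2^2+(x-1)(x-s^2)\,y(y-\mu)=0,\qquad y:=u_0^2-xu_1^2,$$
in the affine space with coordinates $x,u_0,u_1,z_0,z_1,z_2$. It is rational when $E_s$ is supersingular. It is not stably rational when $\End(E_s)=\Z$.
\end{rem}

\begin{rem}
Frei, Hassett and V\'arilly-Alvarado asked whether a geometrically irrational variety over a number field can have rational reduction at a set of places of positive density \cite[Section 1]{FHVA}. They established such reductions for certain cubic fourfolds which were conjectured to be irrational. The fivefold $Y_2$ over $\Q$ has the property they ask for. In addition, its reduction is geometrically stably irrational at another set of primes of positive density; see Theorem \ref{density}.
\end{rem}

\begin{rem}
We do not treat $p=2$, since the argument rests on quadratic forms and on cohomology with coefficients in $\Z/2$. We also leave Question \ref{question} open in relative dimensions $3$ and $4$.
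\end{rem}

The variety $Y_s$ is birational to the fiber product of a conic bundle and a quadric surface bundle over $\PP^1\times\PP^1$. The discriminant double cover of the quadric surface bundle is a Kummer surface, and the bundle defines a Brauer class $\alpha$ on it. As in \cite{Hassett} and \cite{HPT}, the rational fibers appear when $\alpha$ vanishes. We choose the conic bundle so that its total space is rational and its generic fiber is split by the Kummer surface. The second property allows us to turn a nonzero $\alpha$ into an unramified class of degree $3$.

The idea of killing the residues of a symbol by passing to a quadric goes back to Artin and Mumford \cite{AM} and to Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. Products of quadrics were used for this purpose by Peyre \cite{Peyre} and Asok \cite{Asok}.

The paper is organized in the following way. Section \ref{prelim} collects what we need about unramified cohomology and quadratic forms. In Section \ref{class}, which contains the main new argument, we construct the unramified class. In Section \ref{kummer}, we determine when $\alpha$ vanishes. In Section \ref{model}, we construct the smooth projective family without appealing to resolution of singularities. Theorem \ref{main} is proved in Section \ref{proof}. In Section \ref{reduction}, we apply it to the reductions of varieties over $\Q$.

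\section{Unramified cohomology and quadratic forms}\label{prelim}

In this section, we fix notation and recall some known results. All fields have characteristic different from $2$.

For a field $F$, we write $H^i(F):=H^i(F,\Z/2)$. The cup product of the classes of $a_1,\dotsc,a_i\in F^*$ is denoted by $(a_1,\dotsc,a_i)\in H^i(F)$. We identify $(a,c)\in H^2(F)=\Br(F)[2]$ with the class of the corresponding quaternion algebra. For an extension $F'/F$, we write $(a,c)_{F'}$ for its image in $H^2(F')$.

A discrete valuation $v\colon F^*\to\Z$ with residue field $\kappa(v)$ gives a residue map $\partial_v\colon H^i(F)\to H^{i-1}(\kappa(v))$, which factors through the cohomology of the henselization. If $a_1,\dotsc,a_{i-1}$ are units at $v$, then
\begin{equation}\label{residue}
\partial_v(a_1,\dotsc,a_{i-1},h)=v(h)\cdot(\overline{a}_1,\dotsc,\overline{a}_{i-1}).
\end{equation}
If $F$ is henselian, there is an exact sequence
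\begin{equation}\label{hensel}
0\to H^i(\kappa(v))\to H^i(F)\xrightarrow{\ \partial_v\ }H^{i-1}(\kappa(v))\to0 .
\end{equation}

For an extension $L/k$, the group $H^i_{\nr}(L/k,\Z/2)$ consists of the classes in $H^i(L)$ whose residues vanish at all discrete valuations of $L$ which are trivial on $k$.

\begin{thm}[{Colliot-Th\'el\`ene--Ojanguren \cite[Proposition 1.2]{CTO}}]\label{invariant}
Let $Y$ be a stably rational variety over an algebraically closed field $k$. Then $H^i_{\nr}(k(Y)/k,\Z/2)=0$ for all $i\geq1$.
\end{thm}

We use the Pfister forms
$$\pf{a,c}:=\langle1,-a,-c,ac\rangle,\qquad \pf{a,c,h}:=\pf{a,c}\perp-h\pf{a,c}.$$
The form $\pf{a,c}$ is the norm form of the quaternion algebra $(a,c)$. Its nonzero values form a group, and it is isotropic if and only if $(a,c)=0$.

The next statement combines the theorem of Merkurjev and Suslin on reduced norms \cite[Theorem 12.2]{MS} with the Cassels--Pfister subform theorem \cite[Chapter X, Section 4]{Lam}. See also \cite[Theorems 2.2 and 2.3]{Sch2}.

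\begin{thm}\label{subform}
Let $a,c,h\in F^*$.
\begin{enumerate}
\item We have $(a,c,h)=0$ in $H^3(F)$ if and only if $h$ is a value of $\pf{a,c}$.
\item Let $q$ be a nondegenerate quadratic form of dimension at least $3$ which represents $1$, and let $Q$ be the associated projective quadric. If $(a,c,h)$ is nonzero in $H^3(F)$ and zero in $H^3(F(Q))$, then $q$ is a subform of $\pf{a,c,h}$.
\end{enumerate}
\end{thm}

The following criterion is classical.

\begin{lem}\label{isotropy}
Let $a,c,d\in F^*$. The form $q=\langle1,-a,-c,acd\rangle$ is isotropic over $F$ if and only if $(a,c)_{F(\sqrt d)}=0$.
\end{lem}

\begin{proof}
Over $F(\sqrt d)$, we have $q\simeq\pf{a,c}$. So it suffices to show that $q$ cannot be anisotropic over $F$ and isotropic over $F(\sqrt d)$. If it were, we would have $q\simeq e\langle1,-d\rangle\perp q'$ for some $e\in F^*$ by \cite[Chapter VII, Theorem 3.1]{Lam}. Since $q$ has determinant $d$, the binary form $q'$ would have determinant $-1$. Hence $q'$ would be isotropic, a contradiction.
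\end{proof}

The last result of this section is a special case of known results on the unramified cohomology of conics; see \cite{KRS}. We include a short proof.

\begin{lem}\label{conic}
Let $F$ be a henselian discrete valuation field whose residue field $\kappa$ is a $C_1$ field of characteristic different from $2$. Let $C$ be a smooth projective conic over $F$. If a class in $H^3(F(C))$ has trivial residue at every closed point of $C$, then it is zero.
\end{lem}

\begin{proof}
Consider the localization sequence
$$\bigoplus_{P}H^1(\kappa(P))\xrightarrow{\ i_*\ }H^3_{\text{\'et}}(C,\Z/2)\to H^3(F(C))\to\bigoplus_{P}H^2(\kappa(P)),$$
where $P$ runs over the closed points of $C$. We have to show that $i_*$ is surjective.

We have $H^3(F)=0$ by \eqref{hensel}. Over a separable closure of $F$, the curve $C$ becomes $\PP^1$. Hence the Hochschild--Serre spectral sequence shows that the push-forward map
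$$H^3_{\text{\'et}}(C,\Z/2)\to H^1(F)=F^*/F^{*2}$$
is injective. On the summand $H^1(\kappa(P))$, its composite with $i_*$ is the norm. It is therefore enough to show that every non-square $e\in F^*$ is a norm from some $\kappa(P)$.

This is clear if $C(F)\neq\emptyset$. Otherwise, $C$ corresponds to a quaternion division algebra $A$. A diagonal form of dimension $5$ over $F$ has three coefficients whose valuations have the same parity. Since $\kappa$ is $C_1$, Hensel's lemma shows that the form is isotropic. Hence $e$ is the reduced norm of some $z\in A$. The quadratic field $F(z)$ splits $A$, so it is the residue field of a closed point of $C$, and $e$ is a norm from it.
\end{proof}

\section{Unramified classes on the product of a conic and a quadric surface}\label{class}

In this section, $k$ is an algebraically closed field and $K$ is the function field of a surface over $k$. We fix $a,b,c,d\in K^*$ and put $M:=K(\sqrt d)$. We consider the conic and the quadric surface over $K$ given by
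\begin{equation}\label{CQ}
\begin{aligned}
C&\colon\ u_0^2-au_1^2-bu_2^2=0,\\
Q&\colon\ z_0^2-az_1^2-cz_2^2+acd\,z_3^2=0.
\end{aligned}
\end{equation}
Let $L$ be the function field of $C\times_KQ$.

\begin{prop}\label{key}
Assume that the following conditions hold:
\begin{enumerate}
\item[(a)] $(a,b)\neq0$ in $H^2(K)$, and $(a,b)_M=0$.
\item[(b)] $(a,c)_M\neq0$.
\item[(c)] For every discrete valuation of $K$ which is trivial on $k$, with henselization $K^h$, we have $(a,c)_{K^h(\sqrt d)}=0$.
\end{enumerate}
Then $H^3_{\nr}(L/k,\Z/2)\neq0$.
\end{prop}

We assume (a), (b) and (c) for the rest of this section. By (a), the element $d$ is not a square in $K$, and $C$ has an $M$-point but no $K$-point. Hence $C$ has a closed point $D$ with residue field $M$. Moreover, every closed point of $C$ has even degree over $K$.

Let $D'$ be the closed point $u_2=0$ of $C$. Its residue field is $K(\sqrt a)$, which is not $K$-isomorphic to $M$ by (b). A divisor of degree $0$ on a conic is principal, so there is $h\in K(C)^*$ with
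$$\dv(h)=D-D'.$$
We put
$$\gamma:=(a,c,h)\in H^3(K(C)).$$
Proposition \ref{key} follows from the next two lemmas.

\begin{lem}\label{unramified}
The image of $\gamma$ in $H^3(L)$ lies in $H^3_{\nr}(L/k,\Z/2)$.
\end{lem}

\begin{proof}
Let $v$ be a discrete valuation of $L$ which is trivial on $k$.

First, suppose that $v$ is trivial on $K$. By \eqref{residue}, we have
$$\partial_v\gamma=v(h)\cdot(a,c)_{\kappa(v)}.$$
We may assume $v(h)\neq0$. Then the center of $v$ on $C$ is $D$ or $D'$. If it is $D'$, then $a$ is a square in $\kappa(v)$, so $(a,c)_{\kappa(v)}=0$. If it is $D$, then $d$ is a square in $\kappa(v)$. Since $Q$ is proper over $K$ and has an $L$-point, it has a $\kappa(v)$-point. Lemma \ref{isotropy} then gives $(a,c)_{\kappa(v)}=0$.

Next, suppose that $v$ is not trivial on $K$. Its restriction to $K$ is a multiple of a discrete valuation. The residue field of this valuation has transcendence degree at most $1$ over $k$, so it is $C_1$. Let $K^h\subset L^h$ be the henselizations of $K$ and $L$. Since $K^h/K$ is algebraic and $C$ is geometrically integral, the ring $K^h\otimes_KK(C)$ is the field $K^h(C)$. This field embeds into $L^h$. As $\partial_v$ factors through $H^3(L^h)$, it suffices to show that $\gamma$ vanishes in $H^3(K^h(C))$.

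Let $P$ be a closed point of $C\otimes_KK^h$ at which $h$ has a zero or a pole. Then $\kappa(P)$ contains $K^h(\sqrt d)$ or $K^h(\sqrt a)$. The class $(a,c)$ vanishes over the first field by (c), and it obviously vanishes over the second. By \eqref{residue}, the class $\gamma$ has trivial residue at every closed point of $C\otimes_KK^h$. It is zero in $H^3(K^h(C))$ by Lemma \ref{conic}.
\end{proof}

\begin{lem}\label{nonzero}
The image of $\gamma$ in $H^3(L)$ is nonzero.
\end{lem}

\begin{proof}
Suppose that it is zero. Let $N\colon M(C)^*\to K(C)^*$ be the norm. We claim that
\begin{equation}\label{factor}
h=n\cdot N(h')
\end{equation}
for some $h'\in M(C)^*$ and some nonzero value $n$ of $\pf{a,c}$ over $K(C)$.

If $\gamma=0$ in $H^3(K(C))$, the claim holds with $h'=1$ by Theorem \ref{subform} (1). Otherwise, Theorem \ref{subform} (2) shows that $\langle1,-a,-c,acd\rangle$ is a subform of $\pf{a,c,h}$ over $K(C)$. By Witt cancellation, the element $acd$ is represented by $\langle ac\rangle\perp-h\pf{a,c}$. Thus
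$$hn'=ac\,(t^2-d)$$
for some $t\in K(C)$ and some value $n'$ of $\pf{a,c}$. Since $d$ is not a square in $K(C)$, we have $n'\neq0$. Hence \eqref{factor} holds with $n=ac/n'$ and $h'=t+\sqrt d$.

We rule out \eqref{factor} by a parity argument. Let $\Sigma$ be the set of closed points $P$ of $C$ such that $d$ is a square in $\kappa(P)$. Write $v_P$ for the valuation at $P$, and put $\deg P:=[\kappa(P):K]$. We define a homomorphism
$$\delta\colon K(C)^*\to\Z/2,\qquad \delta(\varphi):=\sum_{P\in\Sigma}v_P(\varphi)\,\frac{\deg P}{2}\bmod2 .$$
Since $D\in\Sigma$ and $D'\notin\Sigma$, we have $\delta(h)=1$.

We show that $\delta(n)=0$. We have $(a,c,n)=0$, and taking the residue at $P$ gives
$$v_P(n)\cdot(a,c)_{\kappa(P)}=0.$$
If $P\in\Sigma$ and $(\deg P)/2$ is odd, then $\kappa(P)$ is an extension of $M$ of odd degree. Hence $(a,c)_{\kappa(P)}\neq0$ by (b), and $v_P(n)$ is even. So every term of $\delta(n)$ is even.

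Finally, we show that $\delta(N(h'))=0$. The divisor of $N(h')$ has degree $0$, and all the integers $\deg P$ are even. Therefore
$$\delta(N(h'))=\sum_{P\notin\Sigma}v_P(N(h'))\,\frac{\deg P}{2}\bmod 2 .$$
A point $P\notin\Sigma$ is inert in the quadratic extension $M(C)/K(C)$, so $v_P(N(h'))$ is even. Hence $\delta(N(h'))=0$.

These three values of $\delta$ contradict \eqref{factor}.
\end{proof}

\section{Brauer classes on Kummer surfaces}\label{kummer}

In this section, we choose the elements $a,b,c,d$. With a view to Section \ref{reduction}, we allow $k$ to be any field of characteristic different from $2$ which contains $\sqrt{-1}$.

Let $s\in U(k)$. We put $K:=k(x,y)$ and
$$f(x):=x(x-1)(x-s^2),\qquad g(y):=y(y-1)(y-\mu).$$
From now on, we take
\begin{equation}\label{data}
a:=x,\qquad b:=y,\qquad c:=y-1,\qquad d:=f(x)g(y).
\end{equation}
The map
$$s\mapsto s':=\frac{1-s}{1+s}$$
is an involution of $U$, and $E_{s'}$ is the curve $w^2=f(x)$. Thus $M=K(\sqrt d)$ is the function field of the Kummer surface of $E_{s'}\times E_s$.

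We need a second model of $E_s$. Let $E$ be the smooth projective curve
$$r^2=(z^2-1)(z^2-s^2)$$
with origin $(z,r)=(1,0)$. If we put $y=-s'(z+1)/(z-1)$, then
$$y-1=\frac{-2(z-s)}{(s+1)(z-1)},\qquad y-\mu=\frac{-2s'(z+s)}{(s+1)(z-1)},$$
and hence
$$g(y)=-\Big(\frac{2s'r}{(s+1)(z-1)^2}\Big)^2 .$$
Since $\sqrt{-1}\in k$, this gives an isomorphism $E\simeq E_s$ of elliptic curves over $k$. It sends $(-1,0)$ to $T_0$. We use it to identify the two curves.

The involution $\iota\colon(z,r)\mapsto(z,-r)$ is multiplication by $-1$. The involution $\tau\colon(z,r)\mapsto(-z,-r)$ preserves the differential $dz/r$, so it is the translation by $T_0$.

\begin{lem}\label{isogeny}
There is an isogeny $\psi\colon E_s\to E_{s'}$ of degree $2$ such that the kernels of $\psi$ and of its dual are the subgroups $\{O,T_0\}$ of $E_s$ and $E_{s'}$, respectively.
\end{lem}

\begin{proof}
The morphism $(z,r)\mapsto(x,w)=(z^2,zr)$ identifies $E_{s'}$ with $E/\langle\tau\rangle$. It sends the points $(\pm1,0)$ to $(1,0)$, and the points $(\pm s,0)$ to $(s^2,0)$. Composing it with the translation by $(1,0)$, we obtain an isogeny $\psi$ with kernel $\{O,T_0\}$. The kernel of its dual is $\psi(E_s[2])=\{O,(0,0)\}$.
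\end{proof}

The next proposition is proved by $2$-descent on an elliptic fibration of the Kummer surface. This way of studying Brauer classes is well known; see \cite{Wittenberg} and \cite{SZ}. We give a direct argument which is valid in positive characteristic as well.

\begin{prop}\label{descent}
Let $e\in\{0,1\}$. The following assertions are equivalent:
\begin{itemize}
\item $(x,y-e)_M=0$.
\item There is an endomorphism $\phi$ of $E_s$ over $k$ with $\phi(T_0)=T_e$.
\end{itemize}
In particular, we always have $(x,y)_M=0$.
\end{prop}

\begin{proof}
We put $F:=k(x)$ and $F':=k(z)$, where $z^2=x$. Let $\sigma$ be the nontrivial automorphism of $F'/F$. The field $M$ is the function field of the elliptic curve
$$\mathscr{E}\colon\ f(x)w^2=g(y)$$
over $F$. We put $T:=(e,0)\in\mathscr{E}(F)$, so that $\dv(y-e)=2[T]-2[O]$. The class $(x,y-e)_M$ vanishes if and only if $y-e$ is a norm from $F'(\mathscr{E})$. We first show that this is equivalent to the following statement:
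\begin{equation}\label{point}
\text{there is $P\in\mathscr{E}(F')$ with $\sigma P-P=T$.}
\end{equation}

Suppose that $y-e=\varphi\cdot\sigma\varphi$ with $\varphi\in F'(\mathscr{E})$. The divisor $Z:=\dv(\varphi)-[T]+[O]$ on $\mathscr{E}_{F'}$ satisfies $Z+\sigma Z=0$. Since $\sigma$ permutes the prime divisors, we can write $Z=\sigma Z'-Z'$. Under the identification $\Pic^0(\mathscr{E}_{F'})=\mathscr{E}(F')$, the class of $Z$ is $-T=T$. Hence the class $P$ of $Z'-(\deg Z')[O]$ satisfies \eqref{point}.

Conversely, suppose that \eqref{point} holds. Then $[T]-[O]+[P]-[\sigma P]$ is the divisor of some $\varphi\in F'(\mathscr{E})^*$. The function $\varphi\cdot\sigma\varphi$ has the same divisor as $y-e$. Thus $y-e=\lambda\,\varphi\cdot\sigma\varphi$ for some $\lambda\in F^*$, and $(x,y-e)_M=(x,\lambda)_M$. In the completion $F((t))$ of $M$ at $O$, the element $y-e$ is $f(x)$ times a square. Since $H^2(F)\to H^2(F((t)))$ is injective, we obtain
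$$(x,\lambda)=(x,f(x))=(x,-x)+(x,1-x)+(x,s^2-x)=0$$
in $H^2(F)$. Here we used that $-1$ is a square. Hence $(x,y-e)_M=0$.

It remains to rewrite \eqref{point}. In the field $k(E)=F'(r)$, we have $f(x)=(zr)^2$. The element $zr$ is fixed by $\tau$, and it changes sign under $\iota$. The field $F'$ is the fixed field of $\iota$, and $\tau$ restricts to $\sigma$ on $F'$. Hence the isomorphism $(y,w)\mapsto(y,zrw)$ from $\mathscr{E}$ to $E_s$ over $k(E)$ identifies $\mathscr{E}(F')$ with the group of $k$-morphisms $P\colon E\to E_s$ satisfying $P\circ\iota=-P$. Under this identification, we have $\sigma P=P\circ\tau$, and $T$ is the constant morphism $T_e$.

The morphisms in this group are exactly those of the form $P=\phi+R$, where $\phi$ is an endomorphism of $E_s$ over $k$ and $R\in E_s[2]$. Since $\tau$ is the translation by $T_0$, we have $P\circ\tau-P=\phi(T_0)$. This proves the equivalence. For the last assertion, take $e=0$ and $\phi=1$.
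\end{proof}

We now verify the local condition of Proposition \ref{key}.

\begin{lem}\label{local}
If $k$ is algebraically closed, the elements \eqref{data} satisfy condition {\rm(c)} of Proposition \ref{key}.
\end{lem}

\begin{proof}
Let $v$ be a discrete valuation of $K$ which is trivial on $k$. The residue fields of $K^h$ and $K^h(\sqrt d)$ are $C_1$. By \eqref{hensel}, a symbol of degree $2$ whose entries have even valuation vanishes over either field.

We put $a':=(x-1)/(x-s^2)$ and $c':=y/(y-\mu)$, so that $d=aa'cc'$ modulo squares. The divisors of $a$ and $a'$ on the $x$-line have disjoint supports. So if one of $a,a'$ has nonzero valuation, the other is a unit with residue in $k^*$, and hence is a square in $K^h$. The same is true of $c$ and $c'$.

We may assume that neither $a$ nor $c$ is a square in $K^h$. Then $v(a')=v(c')=0$. There are three cases.
\begin{itemize}
\item If $v(a)$ and $v(c)$ are even, then $(a,c)_{K^h}=0$.
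\item If exactly one of them is odd, then $v(d)$ is odd. The extension $K^h(\sqrt d)/K^h$ is ramified, so $a$ and $c$ have even valuation in $K^h(\sqrt d)$.
\item If both are odd, then $a'$ and $c'$ are squares in $K^h$. Hence $(a,c)=(a,ac)=(a,d)$ over $K^h$.
\end{itemize}
In each case, $(a,c)$ vanishes over $K^h(\sqrt d)$.
\end{proof}

\section{Construction of a smooth projective family}\label{model}

In this section, we construct the family $\mathscr{Y}\to U$ as a tower of double covers and blow-ups.

By a \emph{good pair} $(X,\Delta)$, we mean a smooth projective $U$-scheme $X$ together with a finite union $\Delta=\bigcup_i\Delta_i$ of prime divisors which has simple normal crossings relative to $U$. That is, for every $m\geq1$, the scheme-theoretic intersection of any $m$ of the $\Delta_i$ is either empty or smooth over $U$ of codimension $m$ in $X$. In particular, $X\setminus\Delta$ is dense in every fiber of $X\to U$.

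\begin{lem}\label{double}
Let $(X,\Delta)$ be a good pair, and let $\varphi$ be an invertible function on $X\setminus\Delta$. The \'etale double cover of $X\setminus\Delta$ obtained by adjoining $\sqrt\varphi$ is isomorphic to $X'\setminus\Delta'$ for some good pair $(X',\Delta')$.
\end{lem}

\begin{proof}
We write $\dv(\varphi)=\sum_im_i\Delta_i$, and call $\Delta_i$ \emph{odd} if $m_i$ is odd. Suppose that two odd components $\Delta_i$ and $\Delta_j$ meet. The blow-up of $X$ along $\Delta_i\cap\Delta_j$, with the reduced inverse image of $\Delta$, is a good pair with the same open part. The function $\varphi$ has even order $m_i+m_j$ along each exceptional component, and the strict transforms of $\Delta_i$ and $\Delta_j$ are disjoint. Hence the number of pairs of odd components which meet decreases. Repeating this, we may assume that the odd components are pairwise disjoint.

Let $B$ be their sum, and write $\dv(\varphi)=B+2B'$. Multiplication by $\varphi$ gives a map $\mathscr{O}_X(2B')\to\mathscr{O}_X$ with image $\mathscr{O}_X(-B)$. It makes $\mathscr{O}_X\oplus\mathscr{O}_X(B')$ into an algebra. Let $X'$ be its relative spectrum, and let $\Delta'$ be the reduced inverse image of $\Delta$. Then $X'$ is finite over $X$, and $X'\setminus\Delta'$ is the given cover.

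\'Etale locally, $X$ is an affine space over $U$ with coordinates $t_1,t_2,\dotsc$, the $\Delta_i$ are coordinate hyperplanes, and $X'$ is given by $t^2=1$ or by $t^2=t_1$. It follows that $X'$ is smooth over $U$. It also follows that the reduced inverse images of the $\Delta_i$, and their intersections, are smooth over $U$ of the expected codimension. Hence $(X',\Delta')$ is a good pair.
\end{proof}

\begin{prop}\label{family}
There is a smooth projective morphism $\mathscr{Y}\to U$ with the following property. For every field $k$ and every $s\in U(k)$, the fiber $Y_s$ is a geometrically integral fivefold. Its function field is that of $C\times_KQ$, where $K=k(x,y)$ and $C,Q$ are given by \eqref{CQ} and \eqref{data}.
\end{prop}

\begin{proof}
Let $\mathscr{Y}^{\circ}\subset\mathbb{A}^2_U\times_U\PP^2_U\times_U\PP^3_U$ be the subscheme on which the two equations \eqref{CQ} hold, and on which $d$ and all the coordinates $u_i,z_j$ are invertible. Each fiber of $\mathscr{Y}^{\circ}\to U$ is geometrically integral and has the required function field.

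Let $H_1\subset\PP^2_U$ be the line $r_0+r_1+r_2=0$, and let $H_2\subset\PP^3_U$ be the plane $t_0+t_1+t_2+t_3=0$. We put
$$X:=\PP^1_U\times_U\PP^1_U\times_UH_1\times_UH_2.$$
Let $\Delta$ be the union of the divisors
$$x\in\{0,1,s^2,\infty\},\qquad y\in\{0,1,\mu,\infty\},\qquad r_i=0,\qquad t_j=0 .$$
The functions $s^2$, $s^2-1$, $\mu$ and $\mu-1=-4s/(1+s)^2$ are invertible on $U$. Hence $(X,\Delta)$ is a good pair.

We define a morphism $\mathscr{Y}^{\circ}\to X\setminus\Delta$ by keeping $x,y$ and putting
\begin{align*}
(r_0:r_1:r_2)&=(u_0^2:-au_1^2:-bu_2^2),\\
(t_0:t_1:t_2:t_3)&=(z_0^2:-az_1^2:-cz_2^2:acd\,z_3^2).
\end{align*}
It exhibits $\mathscr{Y}^{\circ}$ as the cover obtained by adjoining square roots of the five invertible functions
$$-\frac{r_1}{ar_0},\qquad-\frac{r_2}{br_0},\qquad-\frac{t_1}{at_0},\qquad-\frac{t_2}{ct_0},\qquad\frac{t_3}{acd\,t_0}.$$
Applying Lemma \ref{double} five times, we obtain a smooth projective $U$-scheme $\mathscr{Y}$ which contains $\mathscr{Y}^{\circ}$ as a fiberwise dense open subscheme.
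\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Let $\mathscr{Y}\to U$ be the family of Proposition \ref{family}. We begin with the rational fibers.

\begin{lem}\label{rational}
Let $k$ be a field containing $\sqrt{-1}$, and let $s\in U(k)$. If $E_s$ has an endomorphism $\phi$ over $k$ with $\phi(T_0)\notin\{O,T_0\}$, then $Y_s$ is rational over $k$.
\end{lem}

\begin{proof}
Replacing $\phi$ by $\phi+1$ if necessary, we may assume $\phi(T_0)=T_1$. Then $(a,c)_M=0$ by Proposition \ref{descent}. By Lemma \ref{isotropy}, the quadric $Q$ has a $K$-point. Hence $k(Y_s)$ is purely transcendental over $K(C)$. The equation of $C$ is linear in $y$, so $K(C)=k(x,u_0/u_2,u_1/u_2)$ is purely transcendental over $k$.
\end{proof}

\begin{lem}\label{ordinary}
Let $s\in U(\Fpb)$.
\begin{enumerate}
\item If $E_s$ is supersingular, then neither $s$ nor $s'$ satisfies Condition \ref{cond}.
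\item If $E_s$ is ordinary, then at least one of $s$ and $s'$ satisfies Condition \ref{cond}.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The map $\End(E_s)/2\to\End(E_s[2])$ is injective. It is bijective when $\End(E_s)$ has rank $4$. The same applies to $E_{s'}$, which is supersingular by Lemma \ref{isogeny}.

(2) Using the isogeny $\psi$ of Lemma \ref{isogeny}, we regard $R:=\End(E_s)$ and $R':=\End(E_{s'})$ as orders in the same imaginary quadratic field. Since $R[1/2]=R'[1/2]$, the ratio of their conductors is a power of $2$. Hence one of them contains the other. If $R\subset R'$, then every endomorphism of $E_s$ descends along $\psi$, so it preserves $\ker\psi=\{O,T_0\}$. If $R'\subset R$, we argue in the same way with the dual isogeny.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Both $C$ and $Q$ have points over the rational function field $K(\sqrt x)$. Hence $k(Y_s)(\sqrt x)$ is purely transcendental over $k$, and $Y_s$ is unirational.

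(1) This is Lemma \ref{rational}.

(2) We check the hypotheses of Proposition \ref{key}. The class $(a,b)=(x,y)$ is nonzero in $H^2(K)$, because its residue along $y=0$ is nonzero. It vanishes over $M$ by Proposition \ref{descent}, so (a) holds. By Condition \ref{cond}, no endomorphism of $E_s$ sends $T_0$ to $T_1$. So Proposition \ref{descent} also gives (b). Condition (c) is Lemma \ref{local}. We conclude that $H^3_{\nr}(k(Y_s)/k,\Z/2)\neq0$. By Theorem \ref{invariant}, the variety $Y_s$ is not stably rational.

(3) The function $s\mapsto j(E_s)$ is not constant, so $E_s$ is ordinary for all but finitely many $s\in U(\Fpb)$. By Lemma \ref{ordinary} (2), infinitely many $s$ satisfy Condition \ref{cond}.

Now let $A$ be any elliptic curve over $\Fpb$. Since $\End(A)$ has rank at least $2$, some endomorphism acts on $A[2]$ as a non-scalar matrix. Such a matrix does not preserve all three lines of $A[2]$. Hence there is a point $T$ of order $2$ such that $\{O,T\}$ is not preserved by $\End(A)$. We put $A$ in Legendre form $w^2=y(y-1)(y-\nu^2)$ with $T=(0,0)$, where $\nu\neq0,\pm1$. Then $s:=(1-\nu)/(1+\nu)$ lies in $U(\Fpb)$, we have $E_s\simeq A$, and $s$ does not satisfy Condition \ref{cond}. Since $A$ is arbitrary, there are infinitely many such $s$.
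\end{proof}

\section{Rationality of reductions of varieties over $\Q$}\label{reduction}

In this section, we apply Theorem \ref{main} to the points $s=2$ and $s'=-1/3$ of $U(\Z[1/6])$. They give smooth projective schemes $Y_2$ and $Y_{-1/3}$ over $\Z[1/6]$.

For $s=2$, we have $\mu=1/9$. The $j$-invariant of $E_2$ is not integral at $3$, so $E_2$ does not have complex multiplication. Hence $Y_2\otimes\C$ is not stably rational. By Serre's theorem \cite[Chapter IV, Section 2.2]{Serre}, the representation
$$\rho\colon\mathrm{Gal}(\overline{\Q}/\Q)\to\mathrm{GL}_2(\Z_2)$$
on the $2$-adic Tate module of $E_2$ has open image. As in \cite{FHVA}, we combine the open image property with the Chebotarev density theorem to control the reductions of a Brauer class.

\begin{thm}\label{density}
Each of the following sets contains a set of primes of positive natural density:
\begin{itemize}
\item the set of $p\geq5$ such that $Y_2\otimes\F_p$ is rational over $\F_p$;
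\item the set of $p\geq5$ such that $Y_2\otimes\Fpb$ is not stably rational.
\end{itemize}
\end{thm}

\begin{proof}
Choose $n\geq2$ such that the image of $\rho$ contains $1+2^n\mathrm{M}_2(\Z_2)$. Let $N$ be an element of $\End(E_2[2])=\mathrm{M}_2(\F_2)$. Let $S_N$ be the set of primes $p\geq5$ having a Frobenius element whose image under $\rho$ is congruent to $1+2^nN$ modulo $2^{n+1}$. By the Chebotarev density theorem, $S_N$ has positive natural density.

Let $p\in S_N$, and let $\pi$ be the Frobenius endomorphism of $E_2\otimes\F_p$. Taking determinants, we get $p\equiv1\pmod4$, so $\sqrt{-1}\in\F_p$. The trace of $\pi$ is congruent to $2$ modulo $4$, and in particular it is nonzero. Since $p\geq5$, the curve $E_2\otimes\F_p$ is ordinary. Finally, $\phi:=(\pi-1)/2^n$ is an endomorphism defined over $\F_p$, and it acts on the $2$-torsion as $N$.

First, take $N$ with $N(T_0)=T_1$. Then $Y_2\otimes\F_p$ is rational over $\F_p$ by Lemma \ref{rational}.

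Next, take $N\neq0$ with $N(T_0)=O$. The space $\End(E_2\otimes\Fpb)/2$ has dimension $2$. It is spanned by $1$ and $\phi$, because $N$ is not a scalar. Hence Condition \ref{cond} holds over $\Fpb$, and $Y_2\otimes\Fpb$ is not stably rational by Theorem \ref{main} (2).
\end{proof}

The set of primes of geometrically rational reduction can also be infinite and of density zero.

\begin{thm}\label{supersingular}
Let $Z:=Y_2\times Y_{-1/3}$, which is smooth and projective of relative dimension $10$ over $\Z[1/6]$. For a prime $p\geq5$, the following assertions are equivalent:
\begin{enumerate}
\item $Z\otimes\Fpb$ is rational.
\item $Z\otimes\Fpb$ is stably rational.
\item $E_2$ has supersingular reduction at $p$.
\end{enumerate}
The set of these primes is infinite and has density zero.
\end{thm}

\begin{proof}
The implication (1) $\Rightarrow$ (2) is trivial. The implication (3) $\Rightarrow$ (1) follows from Lemma \ref{ordinary} (1) and Theorem \ref{main} (1).

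Suppose that $E_2$ has ordinary reduction at $p$, and put $k:=\Fpb$. By Lemma \ref{ordinary} (2) and Theorem \ref{main} (2), one of the two factors $Y$ of $Z\otimes k$ has a nonzero unramified class of degree $3$. The map $H^3(k(Y))\to H^3(k(Z))$ preserves unramified classes. It is injective, because the other factor has a smooth $k$-point. By Theorem \ref{invariant}, the variety $Z\otimes k$ is not stably rational. This proves (2) $\Rightarrow$ (3).

Every elliptic curve over $\Q$ has infinitely many supersingular primes by Elkies' theorem \cite{Elkies}. At such a prime $p\geq5$, the trace of Frobenius is zero. The matrices of trace zero form a closed subset of measure zero in the open subgroup $\mathrm{Im}(\rho)$ of $\mathrm{GL}_2(\Z_2)$. So these primes have density zero by the Chebotarev density theorem.
\end{proof}

\end{document}
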